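\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.75,hcentering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\allowdisplaybreaks

\begin{document}

\title{\bf The minimality and stability of $x/|x|$ for the $p$-energy and its weighted versions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\small In this paper, we find all exponents and all power weights for which the radial projection $x/|x|$ is an energy minimizing map. The results fall into two parts.

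\vskip0.1in
The first part concerns the inequality
\begin{equation*}
\int_{B}|x|^{\alpha}|\nabla u|^p\,dx\geq\int_{B}|x|^{\alpha}\Big|\nabla\frac{x}{|x|}\Big|^p\,dx,\qquad u:B\to\S^{n-1},\quad u|_{\partial B}=\mathrm{id},
\end{equation*}
where $B$ is the unit ball of $\R^n$, $n\ge2$, $p\geq1$ and $\alpha>p-n$. We prove that it holds for all $u$ if and only if
\begin{equation*}
\alpha\geq-\big(\sqrt{n-p-1}-1\big)^2\quad\text{when }p\leq n-2,\qquad\alpha\geq0\quad\text{when }p\geq n-2.
\end{equation*}
The minimizer is then unique. Above the threshold, and for $p>1$, we also obtain an optimal gradient stability estimate. In particular, $x/|x|$ minimizes the $p$-energy for every real $p\in[1,n)$, which settles the non-integer cases left open by Coron--Gulliver and Hardt--Lin--Wang.

\vskip0.1in
The second part, on which the first one rests, shows that the projection of the round hemisphere onto its equator minimizes the $p$-energy, and even a smaller energy of Jacobian type. We pass from the hemisphere to the ball by radial transformations of Horiuchi type and an average over dilations.}
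\end{abstract}

\tableofcontents

\section{Introduction}\label{sec1}

\subsection{Overview of this paper}\label{sec1.1}
This paper is about the map $u_0(x)=x/|x|$, the basic example of a singular $p$-harmonic map. We decide when it minimizes the $p$-energy with a power weight, and we estimate the distance from a competitor to $u_0$ by its excess of energy.

\vskip0.1in
Subsection \ref{sec1.2} recalls the history of the problem and contains our theorems on the ball, which are proved in Section \ref{sec3}. Subsection \ref{sec1.3} states the result on the hemisphere, which is proved in Section \ref{sec2}.

\vskip0.1in
Our starting point is the transformation $\bar u(r\theta)=u(r^k\theta)$ of Horiuchi \cite{Hor}, as used by Zhou and Zou \cite{ZZ} for the Caffarelli--Kohn--Nirenberg inequality. It trades a power weight for a constant factor between the radial and the angular parts of the gradient. In \cite{ZZ} the extremals are radial, so a surplus in the angular part can be dropped without loss, and sharp constants and stability pass from one weight to another. The map $u_0$ depends only on the angle, so here we drop a surplus in the radial part. The same factor has a second use: our Jacobian energy is concave in it, and this allows us to average inequalities in which it takes different values.

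\subsection{About the weighted \texorpdfstring{$p$}{p}-energy on the ball}\label{sec1.2}
Let $B$ be the unit ball of $\R^n$. We consider the energy
\begin{equation}\label{energy}
E_{p,\alpha}(u):=\int_B|x|^\alpha|\nabla u|^p\,dx,
\end{equation}
where the parameters satisfy
\begin{equation}\label{par}
n\geq2,\qquad p\geq1,\qquad\delta:=n-p+\alpha>0,
\end{equation}
and $u$ belongs to the class
\begin{equation*}
\A_p:=\big\{u\in W^{1,p}_{\rm loc}(\R^n\setminus\{0\};\S^{n-1})\;:\;u=u_0\text{ outside }B\big\}.
\end{equation*}
The condition $\delta>0$ means that $u_0$ has finite energy, namely $E_{p,\alpha}(u_0)=(n-1)^{p/2}|\S^{n-1}|/\delta$. For $\alpha=0$, the maps of finite energy in $\A_p$ are exactly the maps in $W^{1,p}(B;\S^{n-1})$ whose trace is the identity.

Let first $\alpha=0$. For $p=2$, the minimality of $u_0$ was proved by J\"ager and Kaul \cite{JK} when $n\geq7$, by Brezis, Coron and Lieb \cite{BCL} when $n=3$, and by Lin \cite{Lin} for all $n\geq3$. Coron and Gulliver \cite{CG} treated every integer $p\leq n-1$, and Avellaneda and Lin \cite{AL} gave a proof by null Lagrangians. For non-integer exponents, Hardt, Lin and Wang \cite{HLW} covered $n-1<p<n$, and Wang \cite{Wang} reached $p\leq n-2\sqrt{n-1}$ in dimensions $n\geq7$. Later, Hong \cite{Hong} stated the result for all $1<p\leq n-1$. For $p>2$, his argument goes through the assertion that $u_0$ minimizes $E_{2,2-p}$. Bourgoin \cite{Bou} showed that this assertion fails for many values of $p$, and recorded the remaining non-integer cases as open. The simplest one is $n=4$, $2<p<3$.

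\vskip0.1in
For $\alpha\ne0$, Bourgoin \cite{Bou} proved that $u_0$ is minimizing when $\alpha\geq0$ and $p\leq n-1$ is an integer. He also found ranges of negative $\alpha$ in which it does not minimize $E_{2,\alpha}$. In \cite{Bou2} he obtained further pairs $(p,\alpha)$ by an induction on the dimension. As far as we know, the exact range of $\alpha$ has not been determined, even for $p=2$.

\vskip0.1in
Our first main result solves both problems. Set
\begin{equation}\label{thr}
\delta_*:=\begin{cases}
2\sqrt{n-p-1},&p\leq n-2,\\
n-p,&n-2\leq p\leq n,\\
0,&p\geq n.
\end{cases}
\end{equation}

\begin{theorem}\label{thm1}
Assume \eqref{par}. Then $u_0$ minimizes $E_{p,\alpha}$ in $\A_p$ if and only if $\delta\geq\delta_*$, that is, if and only if
\begin{equation*}
\alpha\geq\begin{cases}
-\big(\sqrt{n-p-1}-1\big)^2,&p\leq n-2,\\
0,&p\geq n-2.
\end{cases}
\end{equation*}
In this case $u_0$ is the only minimizer, and every $u\in\A_p$ satisfies
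\begin{equation}\label{rem}
E_{p,\alpha}(u)-E_{p,\alpha}(u_0)\geq\min\Big\{1,\frac p2\Big\}\Big(1-\frac{\delta_*^2}{\delta^2}\Big)\int_B|x|^\alpha|\nabla u|^{p-2}|\partial_ru|^2\,dx.
\end{equation}
In particular, $u_0$ is the unique minimizer of the unweighted $p$-energy for every $1\leq p<n$.
\end{theorem}

\begin{remark}
For $n\geq4$ and $2<p<n$, the theorem shows that $u_0$ minimizes $E_{2,2-p}$ exactly when $p\leq n-2\sqrt{n-3}$. So the unweighted problem cannot be solved in full by a reduction to this quadratic energy.
\end{remark}

\begin{remark}
The first two branches of \eqref{thr} have different causes. For $p\leq n-2$, minimality is lost exactly when the second variation becomes negative. This parallels the Felli--Schneider threshold for the Caffarelli--Kohn--Nirenberg inequality, whose sharpness was proved by Dolbeault, Esteban and Loss \cite{DEL} for $p=2$ and by Fan, Li and Zhang \cite{FLZ} for general $p$. For integer $p$, the same number appears in Morgan's study \cite{Mor} of area-minimizing $(n-p)$-planes through the vertex of a cone. For $n-2<p<n$, minimality is lost because the singularity moves away from the origin.
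\end{remark}

Theorem \ref{thm1} has the following consequences. Part $(i)$ was proved in \cite{Bou} for $p=1$, and the minimality in part $(ii)$ was proved in \cite{CG} for integer $p$.

\begin{corollary}\label{cor}
Let $n\geq2$ and $1\leq p<n$.

$(i)$ If $f:(0,1]\to(0,\infty)$ is nondecreasing, then $u_0$ is the unique minimizer of $\int_Bf(|x|)|\nabla u|^p\,dx$ in $\A_p$.

$(ii)$ If $\Omega\subset\R^n\times\R^l$ is a bounded Lipschitz domain, then $(x,z)\mapsto x/|x|$ is the unique minimizer of the $p$-energy among the maps in $W^{1,p}(\Omega;\S^{n-1})$ with the same trace.
\end{corollary}

Our second main result is the gradient stability above the threshold. The estimate is two-sided, so its remainder term is optimal up to the constant.

\begin{theorem}\label{thm2}
Assume \eqref{par}, $p>1$ and $\delta>\delta_*$. For $u\in\A_p$ of finite energy, set
\begin{equation*}
\mathcal N(u):=\int_B|x|^\alpha\big(|\nabla u_0|+|\nabla u-\nabla u_0|\big)^{p-2}|\nabla u-\nabla u_0|^2\,dx.
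\end{equation*}
There are positive constants $c$ and $C$, depending only on $n,p,\alpha$, such that
\begin{equation}\label{sta}
c\,\mathcal N(u)\leq E_{p,\alpha}(u)-E_{p,\alpha}(u_0)\leq C\,\mathcal N(u).
\end{equation}
\end{theorem}

This applies to the unweighted energy when $1<p<n-2$. For $p\geq2$, it shows that the excess of energy controls $\int_B|x|^\alpha|\nabla u-\nabla u_0|^p\,dx$.

\subsection{About the \texorpdfstring{$p$}{p}-energy on the hemisphere}\label{sec1.3}
Consider the round hemisphere and its projection onto the equator:
\begin{equation*}
\S^n_+:=\{(\xi,h)\in\R^n\times(0,\infty):|\xi|^2+h^2=1\},\qquad U_0(\xi,h):=\frac{\xi}{|\xi|}.
\end{equation*}
For a symmetric matrix $G$, let $\sigma_j(G)$ be the sum of its principal minors of order $j$. For a map $U$ from a Riemannian manifold into a Euclidean space, define
\begin{equation*}
J_jU:=\sigma_j(dU\,dU^T)^{1/2}.
\end{equation*}
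If $U$ takes values in $\S^{n-1}$, then $dU\,dU^T$ has rank at most $n-1$, and Maclaurin's inequality gives
\begin{equation}\label{mac}
\binom{n-1}{j}^{-1}(J_jU)^2\leq\Big(\frac{|dU|^2}{n-1}\Big)^j,\qquad1\leq j\leq n-1,
\end{equation}
with equality for $U=U_0$. Our third main result is the following.

\begin{theorem}\label{thm3}
Let $n\geq2$, $1\leq p<n$ and $j=\lfloor p\rfloor$. If $U\in W^{1,p}(\S^n_+;\S^{n-1})$ has the same trace as $U_0$, then
\begin{equation}\label{hemi}
\int_{\S^n_+}(J_jU)^{p/j}\geq\int_{\S^n_+}(J_jU_0)^{p/j}.
\end{equation}
Consequently, $\int_{\S^n_+}|dU|^p\geq\int_{\S^n_+}|dU_0|^p$.
\end{theorem}

\begin{remark}
The proof uses two known devices. One is the averaging of Coron and Gulliver \cite{CG} over projections onto $j$-dimensional subspheres of the target. The other is the ball construction of Jerrard \cite{Jer} and Sandier \cite{San}, which we carry out in projective space with the help of the Borsuk--Ulam theorem. They can be combined because the ball construction needs only the $j$-dimensional Jacobian, while the inequality $p<j+1\leq2j$ gives the concavity needed in the averaging.
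\end{remark}

\vspace{10pt}
\noindent\textbf{Organization of this paper.} Subsection \ref{sec2.1} proves a sharp energy bound for odd maps between spheres, and Subsection \ref{sec2.2} deduces Theorem \ref{thm3}. In Subsection \ref{sec3.1}, we introduce the radial transformations and transfer \eqref{hemi} to the ball. Subsection \ref{sec3.2} constructs competitors below the threshold and completes the proof of Theorem \ref{thm1}. Theorem \ref{thm2} and Corollary \ref{cor} are proved in Subsection \ref{sec3.3}.

\vspace{10pt}
\noindent\textbf{Notations.} We write $x=r\theta$ with $r=|x|$, and $\nabla_\theta$ is the gradient on $\S^{n-1}$. Matrices carry the Hilbert--Schmidt norm. The symbol $\E$ denotes an average over the variable in its subscript. Positive constants $c,C$ depend only on $n,p,\alpha$ unless a subscript indicates otherwise. The expression $|\nabla u|^{p-2}|\partial_ru|^2$ is taken to be zero where $\nabla u=0$.

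\section{Minimality on the hemisphere}\label{sec2}
Throughout this section, $j\geq1$ is an integer and $j\leq p<j+1$. Since $\sigma_j$ is monotone on nonnegative matrices, $J_j$ does not increase when a map is restricted to a submanifold.

\subsection{An energy bound for odd maps}\label{sec2.1}
By the Borsuk--Ulam theorem, no continuous map $v:\S^{j+1}\to\S^j$ is odd. The next lemma gives the least Jacobian energy of an odd Sobolev map. Define
\begin{equation*}
\Lambda(\rho):=\int_0^{\min\{\rho,\pi/2\}}(\sin t)^{j-p}\,dt,\qquad\rho\geq0.
\end{equation*}
This function is finite because $p<j+1$. It is concave because $p\geq j$, and therefore subadditive.

\begin{lemma}\label{lem1}
If $v\in W^{1,p}(\S^{j+1};\S^j)$ satisfies $v(-x)=-v(x)$, then
\begin{equation}\label{odd}
\int_{\S^{j+1}}(J_jv)^{p/j}\geq2|\S^j|\Lambda(\pi/2).
\end{equation}
Equality holds for $v_0(y,h)=y/|y|$, where $(y,h)\in\R^{j+1}\times\R$.
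\end{lemma}

\begin{proof}
At distance $t$ from a pole we have $J_jv_0=(\sin t)^{-j}$, which gives the last assertion. We prove \eqref{odd} in two steps.

\vskip0.1in
\noindent\emph{Step 1: $v$ is smooth outside a finite set $Z=-Z$.}

The function $J_jv$ is even, so it defines a measure $\mu=|\S^j|^{-1}(J_jv)^{p/j}\,d\mathrm{vol}$ on the projective space $\mathbb P=\S^{j+1}/\{\pm1\}$. Suppose that \eqref{odd} fails, that is,
\begin{equation}\label{contra}
\mu(\mathbb P)<\Lambda(\pi/2).
\end{equation}
Call a finite family of pairwise disjoint closed balls of $\mathbb P$ \emph{admissible} if it covers the image of $Z$ and each of its balls $K$, of radius $\rho(K)\geq0$, satisfies
\begin{equation}\label{good}
\mu(K)\geq\Lambda(\rho(K)).
\end{equation}
The singular points, regarded as balls of radius zero, form such a family. Choose an admissible family with the least number of balls.

By \eqref{contra} and \eqref{good}, all radii are less than $\pi/2$. Thus each ball lifts to two disjoint antipodal balls of $\S^{j+1}$. For each ball, fix one lift and consider the degree of $v$ on a slightly larger concentric sphere. At least one of these degrees is nonzero. Otherwise we could redefine $v$ continuously inside each of these spheres, and by oddness inside the antipodal ones. This would give a continuous odd map from $\S^{j+1}$ to $\S^j$.

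Let $K$ be a ball with nonzero degree, with center $x_0$ and radius $\rho_0$. Let $\rho_1>\rho_0$ be the minimum of $\pi/2$ and the distances from $x_0$ to the other balls. For $\rho_0<t<\rho_1$, the lifted sphere $\Sigma_t$ of radius $t$ about $x_0$ does not meet $Z$, so the degree of $v$ on $\Sigma_t$ is nonzero. Hence $\int_{\Sigma_t}J_jv\geq|\S^j|$. Since $|\Sigma_t|=|\S^j|\sin^jt$, H\"older's inequality yields
\begin{equation*}
\int_{\Sigma_t}(J_jv)^{p/j}\geq|\S^j|(\sin t)^{j-p}.
\end{equation*}
Integrating in $t$, we see that the concentric closed ball $K'$ of radius $\rho_1$ satisfies \eqref{good}. By \eqref{contra} we have $\rho_1<\pi/2$, so $K'$ touches another ball. Replace $K$ by $K'$. The balls of the resulting family $\mathcal F$ satisfy \eqref{good} and overlap only in null sets.

In a geodesic space, two intersecting closed balls of radii $\rho'$ and $\rho''$ lie in a closed ball of radius $\rho'+\rho''$. Starting from $\mathcal F$, merge intersecting balls in this way until the family is disjoint. At least one merger takes place. Each final ball contains a group of balls of $\mathcal F$, and its radius is the sum of their radii. It satisfies \eqref{good} because $\Lambda$ is subadditive. We have found an admissible family with fewer balls, which is a contradiction.

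\vskip0.1in
\noindent\emph{Step 2: the general case.}

We use an odd version of the projection argument of Hardt and Lin \cite{HL}. Take smooth odd maps $v_i:\S^{j+1}\to\R^{j+1}$ with $v_i\to v$ in $W^{1,p}$ and $(v_i,dv_i)\to(v,dv)$ almost everywhere. Fix $0<\varepsilon\leq1/4$, and let $A$ be uniformly distributed among the $(j+1)\times(j+2)$ matrices with $|A|<\varepsilon$.

The map $(x,A)\mapsto v_i(x)-Ax$ is a submersion. By parametric transversality, for almost every $A$ the zeros of $v_i(x)-Ax$ are nondegenerate, hence finite in number. So Step 1 applies to the odd map
\begin{equation*}
v_{i,A}(x):=\frac{v_i(x)-Ax}{|v_i(x)-Ax|}.
\end{equation*}
Moreover,
\begin{equation}\label{dom}
(J_jv_{i,A})^{p/j}\leq C|v_i(x)-Ax|^{-p}(1+|dv_i|^p).
\end{equation}
For $|x|=1$, the random vector $Ax\in\R^{j+1}$ has a bounded density that does not depend on $x$. As $p<j+1$, it follows that $\E_A|v_i(x)-Ax|^{-p}\leq C_\varepsilon$. Therefore
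\begin{equation*}
\E_A\int_{\{|v_i|<1/2\}}(J_jv_{i,A})^{p/j}\leq C_\varepsilon\int_{\{|v_i|<1/2\}}(1+|dv_i|^p)\longrightarrow0,
\end{equation*}
because the measure of $\{|v_i|<1/2\}$ tends to zero and the functions $|dv_i|^p$ are uniformly integrable. On the complementary set we have $|v_i(x)-Ax|\geq1/4$, so \eqref{dom} and Vitali's theorem allow us to pass to the limit. We obtain
\begin{equation*}
\E_A\int_{\S^{j+1}}\Big(J_j\frac{v-Ax}{|v-Ax|}\Big)^{p/j}\geq2|\S^j|\Lambda(\pi/2).
\end{equation*}
Letting $\varepsilon\to0$ gives \eqref{odd} by dominated convergence.
\end{proof}

\subsection{Averaging over subspheres of the target}\label{sec2.2}
Now let $j\leq n-1$, and let $Y$ be uniformly distributed among the $(j+1)$-dimensional subspaces of $\R^n$. Write $P_Y$ for the orthogonal projection onto $Y$, and set $\pi_Y(\omega)=P_Y\omega/|P_Y\omega|$ for $\omega\in\S^{n-1}\setminus Y^\perp$. The number $\E_Y|P_Y\omega|^{-p}$ does not depend on $\omega$, and it is finite because $p<j+1$. Put
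\begin{equation*}
\kappa:=\binom{n-1}{j}^{-\frac p{2j}}\E_Y|P_Y\omega|^{-p}.
\end{equation*}

\begin{lemma}\label{lem2}
Let $U\in W^{1,p}(\S^n_+;\S^{n-1})$ have the same trace as $U_0$. For almost every $Y$, the map $\pi_Y\circ U$ belongs to $W^{1,p}$ and has the same trace as $\pi_Y\circ U_0$. Moreover,
\begin{equation}\label{ave}
\E_Y\big(J_j(\pi_Y\circ U)\big)^{p/j}\leq\kappa\,(J_jU)^{p/j}\quad\text{a.e. in }\S^n_+,
\end{equation}
with equality when $U=U_0$.
\end{lemma}

\begin{proof}
By Fubini's theorem, $|P_YU|^{-p}(1+|dU|^p)$ is integrable for almost every $Y$. For such $Y$, the maps $P_YU/\max\{|P_YU|,\varepsilon\}$ converge to $\pi_Y\circ U$ in $W^{1,p}$ as $\varepsilon\to0$. This proves the first assertion and justifies the chain rule.

Fix a point, put $\omega=U$ there, and regard $G=dU\,dU^T$ as an operator on $\omega^\perp$. We have $d\pi_Y(\omega)=|P_Y\omega|^{-1}P_W$, where $W=Y\cap\omega^\perp$ has dimension $j$. Thus
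\begin{equation*}
\big(J_j(\pi_Y\circ U)\big)^{p/j}=|P_Y\omega|^{-p}\det(P_WG|_W)^{\frac p{2j}}.
\end{equation*}
The orthogonal maps fixing $\omega$ preserve both $|P_Y\omega|$ and the law of $Y$. Hence $W$ is uniformly distributed in $\omega^\perp$ and independent of $|P_Y\omega|$. Computing $\sigma_j(G)$ in a random orthonormal basis of $\omega^\perp$, we find
\begin{equation*}
\E_W\det(P_WG|_W)=\binom{n-1}{j}^{-1}\sigma_j(G).
\end{equation*}
Since $p<2j$, Jensen's inequality gives \eqref{ave}. For $U=U_0$, the operator $G$ is a multiple of the identity, so the determinant does not depend on $W$ and equality holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $Y$ as in Lemma \ref{lem2} and write $\xi=y+z$ with $y\in Y$ and $z\in Y^\perp$. Set $V=\pi_Y\circ U$ and $V_0=\pi_Y\circ U_0=y/|y|$. For $|z|<1$, the slice
\begin{equation*}
H_z:=\{(y+z,h):y\in Y,\ h>0,\ |y|^2+h^2=1-|z|^2\}
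\end{equation*}
is a round hemisphere of dimension $j+1$. The volume element of $\S^n_+$ is $(1-|z|^2)^{-1/2}\,d\mathrm{vol}_{H_z}\,dz$. When $j=n-1$, there is only one slice.

For almost every $z$, the restriction $V|_{H_z}$ belongs to $W^{1,p}$ and has trace $y/|y|$. This trace is odd in $y$. So the restriction extends to a $W^{1,p}$ map on the whole sphere which is odd in $(y,h)$. After rescaling, Lemma \ref{lem1} gives
\begin{equation*}
\int_{H_z}(J_jV)^{p/j}\geq\int_{H_z}\big(J_j(V|_{H_z})\big)^{p/j}\geq\int_{H_z}\big(J_j(V_0|_{H_z})\big)^{p/j}=\int_{H_z}(J_jV_0)^{p/j}.
\end{equation*}
The last equality holds because the gradients of the components of $V_0$ lie in $Y\cap y^\perp$, which is tangent to $H_z$. We integrate in $z$, average in $Y$ and apply Lemma \ref{lem2}:
\begin{equation*}
\kappa\int_{\S^n_+}(J_jU)^{p/j}\geq\E_Y\int_{\S^n_+}(J_jV)^{p/j}\geq\E_Y\int_{\S^n_+}(J_jV_0)^{p/j}=\kappa\int_{\S^n_+}(J_jU_0)^{p/j}.
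\end{equation*}
This is \eqref{hemi}. The inequality for the $p$-energy follows from \eqref{mac}.
\end{proof}

\section{Minimality and stability on the ball}\label{sec3}
In this section we write $m:=n-p$, and $j:=\lfloor p\rfloor$ when $p<n$.

\subsection{From the hemisphere to the ball}\label{sec3.1}
We begin with the transformations. For $u\in\A_p$, $b\geq0$ and $\delta>0$, define
\begin{equation*}
e_b:=\frac{|\nabla_\theta u|^2+b|r\partial_ru|^2}{n-1},\qquad
F_{\delta,b}(u):=\int_0^1\int_{\S^{n-1}}\big(e_b^{p/2}-1\big)r^{\delta-1}\,d\theta\,dr.
\end{equation*}
With $\delta$ as in \eqref{par}, polar coordinates give
\begin{equation}\label{polar}
E_{p,\alpha}(u)-E_{p,\alpha}(u_0)=(n-1)^{p/2}F_{\delta,1}(u).
\end{equation}
For $k>0$, the transformation $\bar u(r\theta):=u(r^k\theta)$ is a bijection of $\A_p$ that fixes $u_0$. A change of variables shows that
\begin{equation}\label{hor}
F_{\delta,k^2b}(u)=k\,F_{k\delta,b}(\bar u).
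\end{equation}
So the validity of $F_{\delta,b}\geq0$ on $\A_p$ depends only on the product $\delta^2b$.

When $p<n$, we also need the Jacobian counterpart of $e_b$:
\begin{equation*}
G_b:=\nabla_\theta u\,(\nabla_\theta u)^T+b\,(r\partial_ru)(r\partial_ru)^T,\qquad s_b:=\binom{n-1}{j}^{-1}\sigma_j(G_b).
\end{equation*}
The parameter $b$ multiplies a matrix of rank at most one. From this and Maclaurin's inequality,
\begin{equation}\label{aff}
b\mapsto s_b\text{ is affine},\qquad0\leq s_b\leq e_b^j.
\end{equation}
For $u=u_0$ we have $s_b=e_b=1$.

Given an increasing function $r(t)$ on $(0,\pi/2)$, we transplant $u$ to the hemisphere by setting $U(\theta\sin t,\cos t):=u(r(t)\theta)$. Then
\begin{equation*}
\sin^2t\;dU\,dU^T=G_{b(t)},\qquad\text{where }b(t):=\Big(\frac{r'(t)\sin t}{r(t)}\Big)^2.
\end{equation*}
Whenever $U$ belongs to $W^{1,p}$ and has the trace of $U_0$, Theorem \ref{thm3} therefore gives
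\begin{equation}\label{trans}
\int_0^{\pi/2}\int_{\S^{n-1}}\Big(s_{b(t)}\big(r(t)\theta\big)^{\frac p{2j}}-1\Big)(\sin t)^{m-1}\,d\theta\,dt\geq0.
\end{equation}

\begin{lemma}\label{lem3}
Assume \eqref{par}, and let $u\in\A_p$ have finite energy. Then
\begin{equation}\label{key}
F_{\delta,\delta_*^2/\delta^2}(u)\geq0.
\end{equation}
If $p<n$, equality holds only for $u=u_0$.
\end{lemma}

\begin{proof}
Note that $\partial_ru=0$ almost everywhere implies $u=u_0$. We distinguish three cases.

\vskip0.1in
\noindent\emph{Case 1: $0<m\leq2$.}

Here $\delta_*=m$. By \eqref{hor} with $k=m/\delta$, we may assume $\delta=m$. So $u\in W^{1,p}(B)$, and we have to consider $F_{m,1}(u)$. Define
\begin{equation*}
M(t):=\int_0^t(\sin\tau)^{m-1}\,d\tau,\qquad r(t):=\Big(\frac{M(t)}{M(\pi/2)}\Big)^{1/m}.
\end{equation*}
We have $r(0)=0$ and $r(\pi/2)=1$, and $r'$ is bounded between two positive constants. This identifies $\S^n_+$ with $B$ in a bi-Lipschitz way, so \eqref{trans} applies. Moreover,
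\begin{equation*}
(\sin t)^{m-1}dt=mM(\pi/2)\,r^{m-1}dr,\qquad\sqrt{b(t)}=\frac{\sin^mt}{mM(t)}<1,
\end{equation*}
where the inequality follows from $\sin^mt=m\int_0^t(\sin\tau)^{m-1}\cos\tau\,d\tau$. By \eqref{aff},
\begin{equation*}
s_{b(t)}^{\frac p{2j}}\leq e_{b(t)}^{p/2}\leq e_1^{p/2},
\end{equation*}
and the second inequality is strict wherever $\partial_ru\neq0$. Hence $F_{m,1}(u)\geq0$, with equality only for $u=u_0$.

\vskip0.1in
\noindent\emph{Case 2: $m>2$.}

Here $\delta_*^2=4(m-1)$. By \eqref{hor} with $k=2/\delta$, we may assume $\delta=2$, and we have to consider $F_{2,m-1}(u)$. Since $r^{m-1}\leq r$ on $(0,1)$, we again have $u\in W^{1,p}(B)$.

For $L>0$, take $r(t)=L\tan t$. The transplanted map belongs to $W^{1,p}$ and equals $U_0$ near the equator, and $b(t)=1+r^2/L^2$. Thus \eqref{trans} reads
\begin{equation}\label{scale}
\int_0^1\int_{\S^{n-1}}\Big(s_{1+r^2/L^2}^{\frac p{2j}}-1\Big)\,g\Big(\frac rL\Big)\,d\theta\,\frac{dr}r\geq0,\qquad g(\tau):=\frac{\tau^m}{(1+\tau^2)^{\frac{m+1}2}}.
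\end{equation}
We integrate this inequality against $L\,dL$ over $(0,\infty)$. For fixed $r$, the substitution $\tau=r/L$ turns $L\,dL$ into $r^2\tau^{-3}d\tau$. Because $m>2$, the measure $g(\tau)\tau^{-3}d\tau$ is finite. Let $\lambda$ be its normalization to a probability measure. Applying Tonelli's theorem to the two terms separately, we obtain
\begin{equation}\label{mix}
\int_0^1\int_{\S^{n-1}}\Big(\int_0^\infty s_{1+\tau^2}^{\frac p{2j}}\,d\lambda(\tau)-1\Big)\,r\,d\theta\,dr\geq0.
\end{equation}
Next, observe that
\begin{equation*}
\frac{d}{d\tau}\,\frac{\tau^{m-2}}{(1+\tau^2)^{\frac{m-1}2}}=\big[(m-1)-(1+\tau^2)\big]\,g(\tau)\tau^{-3}.
\end{equation*}
The function being differentiated vanishes at $0$ and at $\infty$, so $\int(1+\tau^2)\,d\lambda=m-1$. Since $p<2j$, Jensen's inequality and \eqref{aff} give, at almost every point of $B$,
\begin{equation}\label{jen}
\int_0^\infty s_{1+\tau^2}^{\frac p{2j}}\,d\lambda(\tau)\leq s_{m-1}^{\frac p{2j}}\leq e_{m-1}^{p/2}.
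\end{equation}
Together with \eqref{mix}, this proves $F_{2,m-1}(u)\geq0$.

If $F_{2,m-1}(u)=0$, both inequalities in \eqref{jen} are equalities almost everywhere. By strict concavity, the first one forces the affine function $b\mapsto s_b$ to be constant. The second one then yields
\begin{equation*}
e_{m-1}^j=s_{m-1}=s_0\leq e_0^j,
\end{equation*}
so $\partial_ru=0$.

\vskip0.1in
\noindent\emph{Case 3: $m\leq0$.}

Here $\delta_*=0$. For $0<\eta<1$, apply Case 1 with the exponent $n-\eta$ and the same $\delta$. It shows that $e_{\eta^2/\delta^2}^{(n-\eta)/2}$ has mean at least $1$ with respect to the finite measure $r^{\delta-1}d\theta\,dr$ on $B$. By H\"older's inequality, so does $e_{\eta^2/\delta^2}^{p/2}$. Letting $\eta\to0$, we get $F_{\delta,0}(u)\geq0$ by dominated convergence.
\end{proof}

\subsection{The sharp threshold}\label{sec3.2}
It remains to find better competitors when $\delta<\delta_*$.

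\begin{lemma}\label{lem4}
Assume \eqref{par} and $\delta<\delta_*$. Then $E_{p,\alpha}(u)<E_{p,\alpha}(u_0)$ for some $u\in\A_p$.
\end{lemma}

\begin{proof}
Fix a unit vector $\omega$. For a smooth real function $a=a(r)$, consider
\begin{equation*}
u(r\theta)=\frac{\theta+a(r)\omega}{|\theta+a(r)\omega|}.
\end{equation*}
Put $\zeta=\theta\cdot\omega$ and $Q=|\theta+a\omega|^2=1+2a\zeta+a^2$. Differentiation gives
\begin{equation*}
|\nabla_\theta u|^2=\frac{n-1}Q-\frac{a^2(1-\zeta^2)}{Q^2},\qquad|r\partial_ru|^2=\frac{(ra')^2(1-\zeta^2)}{Q^2}.
\end{equation*}
The means of $\zeta$ and $\zeta^2$ over $\S^{n-1}$ are $0$ and $1/n$. Hence the mean of $Q^{-p/2}$ is $1+\frac{p(2-m)}{2n}a^2+O(|a|^3)$. When $|a|+|ra'|$ is small, it follows that
\begin{equation}\label{exp}
\frac1{|\S^{n-1}|}\int_{\S^{n-1}}\big(e_1^{p/2}-1\big)\,d\theta=\frac p{2n}\big[(ra')^2-(m-1)a^2\big]+O\big((|a|+|ra'|)^3\big).
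\end{equation}

\noindent\emph{Case 1: $m>2$ and $\delta^2<4(m-1)$.}

The best constant in Hardy's inequality $\int(r\varphi')^2r^{\delta-1}dr\geq c\int\varphi^2r^{\delta-1}dr$ on $C_c^\infty(0,1)$ is $\delta^2/4$. So there is $\varphi\in C_c^\infty(0,1)$ with
\begin{equation*}
\int_0^1\big[(r\varphi')^2-(m-1)\varphi^2\big]r^{\delta-1}\,dr<0.
\end{equation*}
For $a=\varepsilon\varphi$ with $\varepsilon$ small, \eqref{exp} gives $F_{\delta,1}(u)<0$.

\vskip0.1in
\noindent\emph{Case 2: $0<\delta<m\leq2$.}

Now $\alpha<0$. By scaling, it suffices to find a better competitor on some ball $B_{2R}$. Let $\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Take $a(r)=\chi(r/R)/r$ with $R$ large. On $B_{2R}\setminus B_R$ we have $|a|+|ra'|=O(1/R)$. By \eqref{exp}, this annulus contributes $O(R^{\delta-2})$ to the difference of the energies, and this tends to zero as $R\to\infty$.

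On $B_R$ we have $u=(x+\omega)/|x+\omega|$. Set
\begin{equation*}
H(\rho):=\int_{B_\rho}\big(|x+\omega|^{-p}-|x|^{-p}\big)\,dx.
\end{equation*}
Since $|x|^{-p}$ is strictly decreasing in $|x|$, we have $H(\rho)<0$ for all $\rho>0$. Also $\rho^\alpha H(\rho)=O(\rho^\delta)$ as $\rho\to0$. The contribution of $B_R$ is $(n-1)^{p/2}$ times
\begin{align*}
\int_{B_R}|x|^\alpha\big(|x+\omega|^{-p}-|x|^{-p}\big)\,dx&=R^\alpha H(R)+|\alpha|\int_0^R\rho^{\alpha-1}H(\rho)\,d\rho\\
&\leq|\alpha|\int_0^1\rho^{\alpha-1}H(\rho)\,d\rho.
\end{align*}
The last quantity is negative and independent of $R$. Thus $u$ has less energy than $u_0$ when $R$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $\delta<\delta_*$, then $u_0$ is not minimizing by Lemma \ref{lem4}. Let $\delta\geq\delta_*$ and $b=\delta_*^2/\delta^2\leq1$. We may assume that $u$ has finite energy. By \eqref{polar},
\begin{align*}
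E_{p,\alpha}(u)-E_{p,\alpha}(u_0)=&\;(n-1)^{p/2}F_{\delta,b}(u)\\
&+\int_B|x|^\alpha\Big[|\nabla u|^p-\big(|\nabla u|^2-(1-b)|\partial_ru|^2\big)^{p/2}\Big]dx.
\end{align*}
The first term on the right is nonnegative by Lemma \ref{lem3}. To the second we apply the inequality $1-(1-t)^{p/2}\geq\min\{1,p/2\}\,t$, valid for $0\leq t\leq1$. This proves \eqref{rem}.

Suppose that $E_{p,\alpha}(u)=E_{p,\alpha}(u_0)$. If $p<n$, then $u=u_0$ by the equality case of Lemma \ref{lem3}. If $p\geq n$, then $b=0$ and \eqref{rem} gives $\partial_ru=0$, so again $u=u_0$.
\end{proof}

\subsection{Gradient stability and further consequences}\label{sec3.3}
The remainder in \eqref{rem} involves only the radial derivative. A Hardy inequality along rays will let us control the full gradient.

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $w=u-u_0$, $Du=(r\partial_ru,\nabla_\theta u)$ and $d\nu=r^{\delta-1}d\theta\,dr$ on $B$. Then $|w|\leq2$ and $|Du_0|^2=n-1$. Let $\mathcal D=E_{p,\alpha}(u)-E_{p,\alpha}(u_0)$ and
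\begin{equation*}
\mathcal R:=|Du|^{p-2}|r\partial_ru|^2,\qquad\mathcal B:=|Du|^p-|Du_0|^p-p|Du_0|^{p-2}Du_0\cdot Dw.
\end{equation*}
Since $p>1$, Taylor's formula gives the standard bounds
\begin{equation*}
c\,(1+|Dw|)^{p-2}|Dw|^2\leq\mathcal B\leq C(1+|Dw|)^{p-2}|Dw|^2.
\end{equation*}
So $\int\mathcal B\,d\nu$ is finite and comparable to $\mathcal N(u)$. On almost every sphere, the identities $-\Delta_\theta u_0=(n-1)u_0$ and $2u_0\cdot w=-|w|^2$ give $\int Du_0\cdot Dw\,d\theta=-\frac{n-1}2\int|w|^2d\theta$. Therefore
\begin{equation}\label{id}
\int\mathcal B\,d\nu=\mathcal D+\frac p2(n-1)^{p/2}\int|w|^2\,d\nu.
\end{equation}
This proves the upper bound in \eqref{sta}.

For the lower bound, we claim that for every $\varepsilon>0$,
\begin{equation}\label{pt}
|w||r\partial_ru|\leq\varepsilon\big(|w|^2+\mathcal B\big)+C_\varepsilon\mathcal R.
\end{equation}
Let $K$ be large. Where $|Du|<1/K$, the left side is at most $2/K$, while $\mathcal B\geq c$. Where $|Du|>K$, it is at most $2|Du|\leq CK^{1-p}\mathcal B$. Fix $K$ so that in both regions it is at most $\varepsilon\mathcal B$. In the remaining region we have $|r\partial_ru|^2\leq K^{|p-2|}\mathcal R$, and Young's inequality gives \eqref{pt}.

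The function $w$ is bounded and vanishes at $r=1$, and $\partial_rw=\partial_ru$. Integrating by parts along rays, we get
\begin{equation*}
\delta\int|w|^2\,d\nu\leq2\int|w||r\partial_ru|\,d\nu.
\end{equation*}
Since $\delta>\delta_*$, \eqref{rem} gives $\int\mathcal R\,d\nu\leq C\mathcal D$. Using \eqref{pt} with $\varepsilon\leq\delta/4$, we find
\begin{equation*}
\int|w|^2\,d\nu\leq\frac{4\varepsilon}\delta\int\mathcal B\,d\nu+C_\varepsilon\mathcal D.
\end{equation*}
We insert this in \eqref{id} and choose $\varepsilon$ small. This yields $\int\mathcal B\,d\nu\leq C\mathcal D$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
$(i)$ Set $\Phi(r)=\int_0^rf(t)t^{m-1}dt$ and $\rho(r)=(\Phi(r)/\Phi(1))^{1/m}$. The function $\rho$ is a locally bi-Lipschitz bijection of $(0,1]$, so the relation $u(r\theta)=\bar u(\rho(r)\theta)$ defines a map $\bar u\in\A_p$. Since $f$ is nondecreasing,
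\begin{equation*}
\frac{r\rho'}{\rho}=\frac{f(r)r^m}{m\Phi(r)}\geq1.
\end{equation*}
Also $f(r)r^{m-1}dr=m\Phi(1)\rho^{m-1}d\rho$. Hence
\begin{equation*}
\int_Bf(|x|)|\nabla u|^p\,dx\geq m\Phi(1)E_{p,0}(\bar u),
\end{equation*}
with equality for $u=u_0$. The assertion follows from Theorem \ref{thm1} with $\alpha=0$.

$(ii)$ Choose $R$ with $\overline\Omega\subset B_R\times\R^l$, and extend a competitor $u$ by $x/|x|$ outside $\Omega$. For almost every $z$, the map $u(\cdot,z)$ belongs to $W^{1,p}(B_R;\S^{n-1})$ and equals $u_0$ outside the slice $\Omega_z=\{x:(x,z)\in\Omega\}$. By Theorem \ref{thm1} and scaling,
\begin{equation*}
\int_{\Omega_z}|\nabla_xu(x,z)|^p\,dx\geq\int_{\Omega_z}|\nabla u_0|^p\,dx,
\end{equation*}
with equality only if $u(\cdot,z)=u_0$. Since $|\nabla u|\geq|\nabla_xu|$, an integration in $z$ finishes the proof.
\end{proof}

\end{document}
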